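\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\ve}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\pp}{\partial}
\newcommand{\CC}{\mathcal C}
\newcommand{\MM}{\mathcal M}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\dv}{\operatorname{div}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\title[Emergence of minimal interfaces]{Emergence of minimal interfaces in large solutions of semilinear wave equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We describe the late-time behavior of large solutions of $\ve^2\Box u=W'(u)$, where $W$ is a balanced double-well potential. Suppose that the data are asymptotic at spatial infinity to a minimal cone. They may be arbitrary on any bounded set. We prove that every blow-down of the solution is a timelike minimal cone with integer multiplicity, and that no energy is left in radiation or ripples at this scale. In two space dimensions the blow-down is unique and polygonal. In particular, two crossing walls either persist or reconnect exactly as Nambu--Goto strings do, and reconnection is stable. On a closed expanding universe we prove that every solution with less energy than the unstable vacuum separates into pure phases, with its energy concentrating on minimal hypersurfaces. The main tools are a sharp virial inequality and a monotonicity formula that follows from it.
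\end{abstract}

\maketitle

\section{Introduction}

We study the initial value problem
\begin{equation}\label{eq}
\ve^2\Box u=W'(u)\ \text{ in }[0,\infty)\times\R^n,\qquad (u,\pp_tu)|_{t=0}=(u_0,u_1),
\end{equation}
where $\Box=-\pp_t^2+\Delta$, $n\ge2$ and $0<\ve\le1$. The potential $W$ is smooth and even, and
\begin{equation}\label{W}
\begin{gathered}
W(1)=0<W''(1),\qquad W'<0\text{ on }(0,1),\qquad W'>0\text{ on }(1,\infty),\\
(u-1)W'(u)\ge2W(u)\ \text{ for large }u.
\end{gathered}
\end{equation}
The main example is the $\phi^4$ model, $W(u)=\frac14(1-u^2)^2$.

\medskip
The theory of cosmological domain walls \cite{K,VS} makes three claims about this equation:
\begin{itemize}
\item in an expanding universe, walls between the phases $u=\pm1$ form out of general initial states;
\item the walls sweep out timelike minimal surfaces;
\item walls that cross reconnect.
\end{itemize}
The second claim was proved by Jerrard \cite{J}, and to arbitrary order in $\ve$ by del Pino, Jerrard and Musso \cite{dPJM}. These theorems start from a given smooth embedded minimal surface, choose data adapted to it, and hold on a bounded time interval. In contrast, the elliptic and parabolic Allen--Cahn equations are known to produce interfaces from general solutions, through singularities \cite{Ch,HT,Il}.

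There is a reason for this gap. The wave equation does not dissipate energy, and for general sequences of solutions, radiation and fine ripples on the wall change the limiting law of motion \cite{N,J}.

\medskip
In this paper we show that, in two general settings, the obstruction disappears when a \emph{fixed} solution is observed at late times. The interior of a light cone is an expanding universe, and expansion drains the energy of everything except walls at rest. We turn this remark into a monotonicity formula. It requires no ansatz and no smallness, and it holds through singularities and changes of topology of the interface.

\subsection{Some preliminaries}
Solutions are always of class $C^2$. For a solution of $\ve^2\Box_gu=W'(u)$ on a Lorentzian manifold, the Lagrangian and the stress-energy tensor are
\[
L=\tfrac\ve2\,g(\nabla u,\nabla u)+\tfrac1\ve W(u),\qquad T=T[u]=\ve\,du\otimes du-Lg .
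\]
An \emph{observer} is a unit timelike vector field $v$. It defines the kinetic, gradient, potential and total energy densities
\[
K=\ve(vu)^2,\quad G=\ve\, g(\nabla u,\nabla u)+K,\quad P=\tfrac1\ve W(u),\quad \rho=\tfrac12(K+G)+P .
\]
Let $w$ be the odd increasing solution of $w''=W'(w)$ with $w(\pm\infty)=\pm1$. Its energy is $\sigma=\int_{-1}^1\sqrt{2W}$. To a rectifiable timelike hypersurface $\Gamma$ with unit normal $\nu$, Lorentzian area $dA$ and multiplicity $\theta$ we associate
\[
T_\Gamma=-\sigma\theta\,(g-\nu\otimes\nu)\,dA .
\]
The condition $\dv T_\Gamma=0$ is the weak form of the minimal surface equation.

Inside the light cone $|x|<t$ we use the coordinates
\begin{equation}\label{milne}
(t,x)=\tau(\cosh\eta,\ \omega\sinh\eta),\qquad \tau=e^s,\quad |\omega|=1 .
\end{equation}
The Minkowski metric becomes $e^{2s}(-ds^2+g_{\HH^n})$, where $\HH^n=\{\tau=1\}$ is hyperbolic space. The cone over a hypersurface of $\HH^n$ is timelike, and it is minimal exactly when the hypersurface is minimal.

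Finally, $u^\lambda(t,x)=u(\lambda t,\lambda x)$ solves \eqref{eq} with $\ve/\lambda$ in place of $\ve$, and we compute its densities with that parameter. Thus the blow-down $\lambda\to\infty$ is a sharp interface limit.

\subsection{Statement of the main results}

$\bullet$ Let $\CC\subset\R^n$ be a minimal hypercone, smooth and embedded away from the origin. Let $\chi_0:\R^n\setminus\CC\to\{\pm1\}$ be locally constant and change sign across $\CC$. When $n=2$, $\CC$ is any even number of distinct rays.

$\bullet$ Let $\rho_0$ be the energy density for $v=\pp_t$. We assume that for some $A>0$, some $\gamma_0\in(0,1)$ and all $R\ge1$,
\begin{equation}\label{H}
\int_{B_R}\rho_0(0,x)\,dx\le\sigma\mathcal H^{n-1}(\CC\cap B_R)+AR^{n-1-\gamma_0},\qquad
\int_{B_R}|u_0-\chi_0|\le AR^{n-\gamma_0}.
\end{equation}
This is a condition at infinity only. For instance, it holds if the data are arbitrary in some ball and describe a wall at rest on $\CC$ outside it.

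\begin{theorem}\label{t1}
Let $u$ be any global solution of \eqref{eq} that satisfies \eqref{H}. Every sequence $\lambda_j\to\infty$ has a subsequence along which
\[
T[u^{\lambda_j}]\rightharpoonup T_\Gamma\quad\text{as measures in }\{t>0\}.
\]
Here $\Gamma$ is a dilation-invariant timelike hypersurface with integer multiplicity, and $\dv T_\Gamma=0$. In $\{|x|>t\}$ it is $\R\times\CC$ with multiplicity one. In $\{|x|<t\}$ it is the cone over a stationary integral varifold $V$ in $\HH^n$. It gives no mass to $\{|x|=t\}$.

Moreover $L-2P\to0$ in $L^1_\loc$, and $u^{\lambda_j}\to\chi$ in $L^2_\loc$ at each positive time. The function $\chi$ takes the values $\pm1$, equals $\chi_0$ in $\{|x|>t\}$, and changes sign exactly where the multiplicity of $\Gamma$ is odd.
\end{theorem}

For the $\phi^4$ model with $n\le4$, all smooth data give global solutions \cite{SS}. The cone $\CC$ need not be stable. In the plane we obtain a complete description.

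\begin{theorem}\label{t2}
Let $n=2$, and let the rays of $\CC$ have directions $\omega_1,\dots,\omega_l$.
\begin{enumerate}
\item The limit in Theorem \ref{t1} is unique, so that $u(t,tx)\to\chi(1,x)$ in $L^2_\loc(\R^2)$ as $t\to\infty$. In the unit disc, $\Gamma\cap\{t=1\}$ is a finite network of straight segments. It meets the unit circle exactly at the points $\omega_i$, with multiplicity one.
\item If $l=4$, this network consists of two chords joining the $\omega_i$ in pairs. Either the chords cross, or they are disjoint, in which case we say that the walls \emph{reconnect}.
\item Let $l=4$, consider the $\phi^4$ model, and fix $\ve,A,\gamma_0$. Among the smooth data that satisfy \eqref{H}, those for which the walls reconnect form a relatively open subset of $H^1_\loc\times L^2_\loc$. This set is nonempty if $A$ is large.
\end{enumerate}
\end{theorem}

After reconnection, each wall has a straight middle piece between two corners that travel at the speed of light. This is the intercommutation rule for Nambu--Goto strings \cite{VS}. The crossing cannot be excluded, since it occurs for the static saddle solution \cite{DFP}.

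On a closed expanding universe no reference surface is needed.

\begin{theorem}\label{t3}
Let $(M,g_M)$ be a closed connected Riemannian $n$-manifold, and let $g=-dt^2+a(t)^2g_M$ with $a(t)=t^p$, $0<p\le1$. Let $u$ be any solution of $\Box_gu=W'(u)$ on $[1,\infty)\times M$. Put $E(t)=\int_M\rho\,d\mathrm{vol}_M$, with $v=\pp_t$. Suppose that $E(t_0)<W(0)\,\mathrm{vol}(M)$ for some $t_0$.

Then $a(t)E(t)$ has a finite limit. Moreover, there is a set $\mathcal B\subset[1,\infty)$ with $\int_{\mathcal B}dt/t<\infty$, empty if $p=1$, such that every sequence $t_j\to\infty$ outside $\mathcal B$ has a subsequence along which
\[
a(t_j)\,\rho(t_j,\cdot)\,d\mathrm{vol}_M\rightharpoonup\sigma\|V\|,\qquad u(t_j,\cdot)\to\chi\ \text{ in }L^2(M).
\]
Here $V$ is a stationary integral $(n-1)$-varifold in $M$, possibly zero, and $\chi:M\to\{\pm1\}$ changes sign exactly where $V$ has odd multiplicity.
\end{theorem}

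The energy hypothesis is necessary, since the conclusion implies $E(t)\to0$. The rate $1/a$ is optimal: if $u$ is odd under an isometry of $M$, then so is $\chi$, and $V\ne0$. The theorem includes the radiation and matter eras, $p=\frac12$ and $p=\frac23$, on the three-torus.

All three theorems concern macroscopic scales. We do not locate the walls to within $O(\ve)$, and we prove uniqueness of the limit only in Theorem \ref{t2}.

\medskip
The idea of the proofs is as follows. In an expanding spacetime the energy, normalized so that it is constant for a wall at rest, decreases at a rate given by the integral of
\begin{equation}\label{D}
D:=nT(v,v)+\operatorname{tr}T=Q+\tfrac{n-1}2K,\qquad Q:=\tfrac n2K+\tfrac12G-P .
\end{equation}
The quantity $Q$ has no pointwise sign. In Section \ref{s2} we prove that it is nonnegative on average, up to an error that is a positive power of $\ve$. Such errors can be summed over all scales, so the kinetic energy tends to zero. In Section \ref{s3} we show that this alone forces convergence to a stationary integral varifold. In Minkowski space the normalized energy is infinite, and Section \ref{s4} gives the estimates needed to renormalize it.

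\subsection{More about prior work}
The papers \cite{J,GJ,EJ,dPJM} treat prepared data, for as long as the limiting surface is smooth. Bellettini, Novaga and Orlandi \cite{BNO} obtain a stationary Lorentzian varifold beyond singularities, but they \emph{assume} density bounds, a timelike condition and equipartition of energy. In the setting of Theorem \ref{t1} we prove rectifiability, the timelike character and equipartition, together with integrality. The global results for $n\ge2$ that we know of concern small perturbations of a planar wall \cite{Cu,X}.

Theorem \ref{t3} is a hyperbolic counterpart of the generation of interfaces \cite{Ch}. Theorem \ref{t1} is analogous to the fact that mean curvature flows out of a cone are modeled on expanders \cite{BW}. Our monotone quantity plays the role of the relative entropy of \cite{BW,DS}, and is a version of renormalized area in $\HH^n$ \cite{GW}. Proposition \ref{compact} extends the theorem of Hutchinson and Tonegawa \cite{HT} to a setting without maximum principle or pointwise bounds.

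Several ideas come from elsewhere.
\begin{itemize}
\item A divergence constraint restricts how a tensor can concentrate; see \cite{DPR,GR,DGPR}. Testing a divergence-free tensor with a Monge--Amp\`ere potential goes back to Serre \cite{Se}. What we need here is the sharp constant together with a power-law error.
\item The use of projections and of Allard's constancy lemma \cite{A2} to obtain density bounds and integrality is familiar for anisotropic varifolds; see \cite{DP}.
\item Section \ref{s4} combines a relative energy in the spirit of \cite{J} with Alinhac's ghost weight \cite{Al} and a multiplier of the type used in \cite{DR}.
\end{itemize}

\section{A virial inequality}\label{s2}

We write $d=n+1$. Spacetime integrals are taken with respect to $d\mathrm{vol}_g$. The constants $C,c,\gamma>0$ may change from line to line. From \eqref{W} we have
\begin{equation}\label{W2}
W(u)\ge c(|u|-1)^2,\qquad (u-1)W'(u)\ge cW(u)\ \text{ for }u\ge\tfrac14 .
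\end{equation}
For compactly supported Lipschitz $X$ and $\zeta$, and for Lipschitz $k:\R\to\R$, the equation gives
\begin{gather}
\int T\cdot\nabla X=0,\label{id1}\\
\int\zeta\Big[k'(u)(G-K)+\tfrac1\ve k(u)W'(u)\Big]=-\ve\int k(u)\,g(\nabla\zeta,\nabla u).\label{id2}
\end{gather}
Our vector fields come from the following lemma, which is proved in Appendix \ref{app}.

\begin{lemma}\label{hess}
Let $d\ge2$ and $0<\delta<\frac12$. Let $Z$ be a compact subset of the torus $\R^d/4\mathbb Z^d$ with $|Z|\le c_d\delta^d$. There is a periodic function $h\in C^2$ such that
\[
-\delta I\le D^2h\le I,\qquad|\nabla h|\le C\delta,\qquad \Delta h\ge1-d\delta\ \text{ on }Z .
\]
\end{lemma}

\begin{prop}\label{virial}
Let $u$ solve $\ve^2\Box_gu=W'(u)$ in an open set $\mathcal U\subset\R^d$. Suppose that $g$, $g^{-1}$, $v$ and a function $\vp\ge0$ are bounded in $C^1$ by $\Lambda\ge1$, and that $\vp$ has compact support at distance at least $1/\Lambda$ from $\pp\mathcal U$. Put $E=\int_{\mathcal U}\rho$ and $m=\ve(1+E)$. Then
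\[
\int\vp\,Q\ \ge\ -C\Lambda^Cm^\gamma E,
\]
where $C$ and $\gamma$ depend only on $n$ and $W$.
\end{prop}

\begin{proof}
{\bf 1}. Since $|Q|\le C\rho$, we may assume that $m$ is smaller than a large negative power of $2\Lambda$. It suffices to prove
\begin{equation}\label{local}
\int\vp Q\ge-C(\kappa+m^\gamma)E
\end{equation}
when $\mathcal U=B_1$, $\operatorname{spt}\vp\subset B_{1/2}$, $\|\vp\|_{C^1}\le1$, and $(g,v)$ is within a small distance $\kappa$ in $C^1$ of the Minkowski metric and $\pp_t$. Indeed, take a partition of unity at scale $r=m^{1/(2d)}$. On each piece make a linear change of coordinates and rescale. The new values of $\kappa$ and $m$ are at most $C\Lambda^Cr$ and $C\Lambda^Cr^{-d}m$, and the enlarged pieces have overlap at most $C\Lambda^C$. Summing \eqref{local} then gives the proposition.

\medskip
{\bf 2}. Let $R=m^{-1/(2d+2)}$, and cover $B_{1/2}$ by a grid of cubes of side $\ve$. Call a cube $q$ \emph{heavy} if $\int_q\rho\ge\ve^n/R$. The closed $R\ve$-neighborhood $Z$ of the heavy cubes has measure
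\[
|Z|\le CR^{d+1}\ve E\le Cm^{1/2}.
\]
Apply Lemma \ref{hess} with $\delta=Cm^{1/(2d)}$, and mollify the resulting function at scale $R\ve$. We obtain $h$ with the same bounds on $\nabla h$ and $S:=D^2h$, and with
\[
\Delta h\ge1-d\delta\ \text{ on heavy cubes},\qquad|\nabla\Delta h|\le C/(R\ve).
\]
Here the derivatives of $h$ are Euclidean derivatives in all $d$ variables.

Let $S'$ be the spatial block of $S$. We use \eqref{id1} with $X=\vp\nabla h$. The terms containing $S_{0i}$ cancel, and we find
\[
\int\vp\,I_1=O\big((\delta+\kappa)E\big),\qquad I_1:=(\Delta h)L-\ve S'(\nabla_xu,\nabla_xu)+S_{00}K .
\]
Next, let
\begin{equation}\label{k}
k(u)=-\tfrac1\pi\sin\pi u\ \text{ for }|u|\le1,\qquad k(u)=u\mp1\ \text{ for }\pm u\ge1 .
\end{equation}
Then $|k'|\le1$, $k^2\le CW$ and $kW'\ge0$. Identity \eqref{id2} with $\zeta=\frac12\vp(1-\Delta h)_+$ gives
\[
\int\vp\,I_2=O(E/R),\qquad I_2:=\tfrac12(1-\Delta h)_+\Big[k'(u)(G-K)+\tfrac1\ve kW'(u)\Big].
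\]

\medskip
{\bf 3}. Put $W_*=(W-\frac12kW')_+$ and $I_3=(1-\Delta h)_+W_*(u)/\ve$. We claim that, pointwise,
\begin{equation}\label{point}
I_1+I_2+I_3\ \ge\ L-G-\tfrac{n-1}2K-C\delta\rho\ =\ -Q-C\delta\rho .
\end{equation}
If $\Delta h\ge1$, then $I_2=I_3=0$. Using $L\ge-K/2$, $S'\le I$ and $\Delta h-1\le n-1+S_{00}$, we get
\[
I_1\ge L-\tfrac12(n-1+S_{00})K-G+S_{00}K,
\]
which gives \eqref{point}. If $\Delta h<1$, we use $S'\le(\Delta h+d\delta)I$ to get $I_1\ge(\Delta h)(L-G)-C\delta\rho$. Since $|k'|\le1$, we also have
\[
I_2+I_3\ge(1-\Delta h)\big(P-\tfrac12G-\tfrac12K\big)=(1-\Delta h)(L-G).
\]
Adding these two inequalities proves \eqref{point}.

\medskip
{\bf 4}. It remains to bound $\int\vp I_3$. On heavy cubes, $I_3\le C\delta\rho$. On the other cubes let $f=\min(1,||u|-1|)$. By Taylor expansion at $\pm1$ and by \eqref{W}, we have $W_*(u)\le Cf^3\le Cf^{2+2/d}$. The Sobolev inequality on $q$ gives
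\[
\frac1\ve\int_qW_*(u)\le C\ve^n\Big(\ve^{-n}\int_q\rho\Big)^{1+1/d}\le CR^{-1/d}\int_q\rho .
\]
This proves \eqref{local}.
\end{proof}

\section{Solutions with small kinetic energy}\label{s3}

We use two known facts. The first is Modica's inequality \cite{Mo}: a bounded entire solution of $\Delta U=W'(U)$ satisfies $|\nabla U|^2\le2W(U)$. The second is Allard's strong constancy lemma.

\begin{lemma}[\cite{A2}]\label{const}
Let $f_j\ge0$ be bounded in $L^1$ of a connected open subset of Euclidean space. Suppose that $\nabla f_j=\dv A_j+B_j$ with $A_j,B_j\to0$ in $L^1$. Then a subsequence converges in $L^1_\loc$ to a constant.
\end{lemma}

\begin{prop}\label{compact}
Let $(M,g_M)$ be a Riemannian $n$-manifold and $I$ an open interval. Let $g_j=\Omega_j(s)^2(-ds^2+g_M)$ on $I\times M$, with $\Omega_j\to\Omega>0$ smoothly. Let $u_j$ solve $\ve_j^2\Box_{g_j}u_j=W'(u_j)$, where $\ve_j\to0$. For $v=\Omega_j^{-1}\pp_s$, assume that $\rho_j$ is bounded in $L^1_\loc$ and that $K_j\to0$ in $L^1_\loc$.

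Then $\frac12G_j-P_j\to0$ in $L^1_\loc$. Let $\Pi_j\subset TM$ be a hyperplane orthogonal to $\nabla_Mu_j$, and let $\mu_j=\Omega_j^{-n}\rho_j\,d\mathrm{vol}_{g_j}$. Along a subsequence,
\[
\mu_j\otimes\delta_{\Pi_j}\rightharpoonup\sigma\,ds\otimes V,\qquad u_j\to\chi\ \text{ in }L^2_\loc,
\]
where $V$ is a stationary integral varifold in $M$, and $\chi:M\to\{\pm1\}$ changes sign exactly where $V$ has odd multiplicity.
\end{prop}

\begin{proof}
We often omit $j$. We work in product coordinates, with a grid of cubes $q$ of side $\ve$.

\medskip
{\bf 1}. Let $\Psi(u)=\int_0^u\sqrt{2W}\,\mathbf 1_{[-1,1]}$. Then $|\pp\Psi(u)|\le C\rho$ and $|\pp_s\Psi(u)|\le C\sqrt{KP}$, while $W(u_j)\to0$ in $L^1_\loc$. Hence, along a subsequence, $u_j\to\chi$ in $L^2_\loc$, where $\chi\in BV_\loc(M;\{\pm1\})$.

Identity \eqref{id2} with $k(u)=\operatorname{sign}(u)(|u|-1)_+$ shows that
\[
b:=K+\mathbf 1_{\{|u|>1\}}\Big(G+\tfrac1\ve(|u|-1)|W'(u)|\Big)\to0\quad\text{in }L^1_\loc .
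\]
By \eqref{W2}, $u^2+W+(1+|u|)|W'|\le C(1+\ve b)$. So \eqref{id2}, with $k(u)=u$ and the square of a cutoff at scale $\ve$, gives
\begin{equation}\label{cacc}
\int_q\rho\le C\Big(\ve^n+\int_{3q}b\Big).
\end{equation}

\medskip
{\bf 2}. \emph{Let $B$ be a small coordinate ball and let $\eta>0$. There are families $\mathcal Q_j$ of cubes such that}
\begin{equation}\label{few}
\#\mathcal Q_j\le C_\eta\,\ve^{-n}\int_B\rho,\qquad\int_{\frac78B\setminus\bigcup\mathcal Q_j}\rho\le\eta\int_B\rho+o(1).
\end{equation}

In this step call $q$ heavy if $\int_{3q}\rho\ge\lambda\ve^n$, where $\lambda$ is small, and light otherwise. On $3q$, for $q$ light, apply the Poincar\'e and Sobolev inequalities to the truncation of $2u$ to $[-1,1]$. This gives a sign $\iota=\pm1$ such that
\begin{equation}\label{wrong}
\ve^{-1}\big|3q\cap\{\iota u<\tfrac14\}\big|\le C\lambda^{1/d}\int_{3q}\rho .
\end{equation}
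Light cubes that touch therefore have the same sign.

Let $\zeta$ be the minimum of $1$ and $(R\ve)^{-1}$ times the distance to the heavy cubes. Let $\vp$ be a cutoff in $B$ that equals $1$ on $\frac78B$. We test the equation with the Lipschitz function $\vp\zeta\,(u-\iota)$. By \eqref{W2},
\[
(u-\iota)W'(u)\ge cW(u)-C\mathbf 1_{\{\iota u<1/4\}},\qquad(u-\iota)^2\le CW(u)+C\mathbf 1_{\{\iota u<1/4\}}.
\]
With \eqref{wrong}, this yields $\int\vp\zeta\rho\le C(R^{-1}+\lambda^{1/d})\int_B\rho+o(1)$. Take $R$ large and $\lambda$ small, and let $\mathcal Q_j$ consist of the cubes that meet $\{\zeta<1\}$. This proves \eqref{few}, with $C_\eta$ independent of the radius of $B$.

\medskip
{\bf 3}. \emph{Local limits.} Let $X_j$ be points in a compact set such that $\ve^{-n}\int_{B(X_j,R\ve)}b\to0$ for every $R$. Put $U_j=u_j(X_j+\ve\,\cdot\,)$. By \eqref{cacc}, a subsequence converges to some $U$, weakly in $H^1_\loc$ and almost everywhere.

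The definition of $b$ shows that $U$ is independent of time and that $|U|\le1$. It also shows that $W(U_j)$, $W'(U_j)$ and $U_jW'(U_j)$ converge in $L^1_\loc$. Hence $\Delta U=W'(U)$ in $\R^n$, for a constant metric. Testing the equations with $\zeta U_j$ and $\zeta U$ shows that the Dirichlet integrals converge, so $U_j\to U$ strongly in $H^1_\loc$. Modica's inequality applies to $U$.

Arguing by contradiction, we deduce that for each $\eta'>0$ there are $R$ and $\delta$ such that, for large $j$,
\[
\int_{Rq}b\le\delta\ve^n\quad\Longrightarrow\quad\int_q(\tfrac12G-P)_+\le\eta'\ve^n .
\]
Only $o(\ve^{-n})$ cubes violate the hypothesis, and by \eqref{cacc} they carry energy $o(1)$. Taking $\eta'=\eta/C_\eta$ and using \eqref{few}, we find that $(\frac12G-P)_+\to0$ in $L^1_\loc$. On the other hand, Proposition \ref{virial} gives $\liminf\int\vp(\frac12G-P)\ge0$ for every $\vp\ge0$. Therefore $\frac12G-P\to0$ in $L^1_\loc$.

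\medskip
{\bf 4}. \emph{Stationarity.} Let $\widetilde\Pi_j=\R\pp_s\oplus\Pi_j$. By Step 3, the mixed tensor $T$ differs from $-\rho$ times the projection onto $\widetilde\Pi_j$ by $o(1)$ in $L^1_\loc$. We insert $\Omega_j^{-n}X$ in \eqref{id1} and use the conformal form of $g_j$. This gives
\begin{equation}\label{stat}
\int\dv_{\widetilde\Pi_j}X\,d\mu_j=\int A_j\cdot\nabla X+B_j\cdot X,\qquad A_j,B_j\to0\text{ in }L^1_\loc,
\end{equation}
where the divergence refers to the Riemannian metric $ds^2+g_M$. So $\mu_j\otimes\delta_{\widetilde\Pi_j}$ subconverges to a stationary $n$-varifold in $I\times M$. Call its weight $\mu$. Taking $X=f\pp_s$ shows that $\mu$ is invariant under translations in $s$. It remains to show that $\mu/\sigma$ is integer rectifiable, and to determine the parity.

\medskip
{\bf 5}. \emph{Rectifiability.} We claim that, locally, there is $c_0>0$ such that for small $r$
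\begin{equation}\label{halve}
\mu(B_r)\le c_0r^n\quad\Longrightarrow\quad\mu(B_{r/2})\le2^{-d-1}\mu(B_r).
\end{equation}
Rescale normal coordinates so that $B_r$ becomes $B_1$, with mass $m_0=r^{-n}\mu(B_r)\le c_0$. Apply \eqref{few} with $B=B_{7/8}$. The projection of $\bigcup\mathcal Q_j$ onto each coordinate hyperplane $e_i^\perp$ has measure at most $C_\eta c_0$. Lemma \ref{hess}, in dimension $n$, gives functions $h_i$ on these hyperplanes, with $\delta=C_\eta c_0^{1/n}$.

Let $\nu$ be the unit normal to $\widetilde\Pi_j$. Its projection onto $e_i^\perp$ has squared length $1-\nu_i^2$. Since $D^2h_i\ge-\delta I$, it follows that
\[
\dv_{\widetilde\Pi_j}\nabla h_i\ge\nu_i^2\,\Delta h_i-C\delta .
\]
Let $X=\vp\sum_i\nabla h_i$, where $\vp$ is a cutoff in $B_{3/4}$ that equals $1$ on $B_{1/2}$. Then
\[
\dv_{\widetilde\Pi_j}X\ge\vp\mathbf 1_{\bigcup\mathcal Q_j}-C(\delta+r).
\]
The fields $X$ are bounded in $C^1$ uniformly in $j$. So \eqref{stat} and \eqref{few} show that the mass of $B_{1/2}$ is at most $C(\eta+\delta+r)m_0$. Choosing $\eta$ and then $c_0$ proves \eqref{halve}.

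If the hypothesis of \eqref{halve} holds for one small radius, iteration gives $\mu(B_r)=o(r^d)$ as $r\to0$. The centers with this property form a $\mu$-null set. Hence $\mu$ has positive $n$-density almost everywhere, and the limit varifold is rectifiable by Allard's theorem \cite{A1}.

\medskip
{\bf 6}. \emph{Integrality.} Blow up at a typical point of $\mu$, and let $\theta_0$ be the density there. A diagonal argument gives a new sequence of solutions on $(-2,2)^d$, with $\ve\to0$ and with metrics converging to the Minkowski metric. In coordinates $(y,z)\in\R^n\times\R$, where $y$ includes time, we have
\[
\mu_j\rightharpoonup\theta_0\mathcal H^n|_{\{z=0\}},\qquad b':=b+\ve|\nabla_yu|^2+|\tfrac12G-P|\to0\ \text{ in }L^1 .
\]
Also $u_j$ converges to constants $\chi_\pm$ in $\{\pm z>0\}$. Let $\vp(z)$ be a cutoff in $(-1,1)$ that equals $1$ for $|z|\le\frac78$. Inserting $X=\vp(z)X'(y)$ in \eqref{stat} and using Lemma \ref{const}, we find
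\[
\int\vp(z)\rho_j(\cdot,z)\,dz\to\theta_0\quad\text{in }L^1_\loc(dy).
\]
Consider the columns $q'\times(-1,1)$, where $q'$ is an $n$-cube of the grid. By Chebyshev's inequality and a diagonal argument, we can select one column for each $j$ with the following properties, in which all integrals are multiplied by $\ve^{-n}$:
\begin{enumerate}
\item its energy tends to $\theta_0$, and the part in $|z|>\frac12$ tends to $0$;
\item the integral of $|u-\chi_\pm|$ over it tends to $0$;
\item for every $R$, the integral of $b'$ over $Rq'\times(-1,1)$ tends to $0$;
\item for every $i$ and large $j$, at most $C_i$ of its cubes carry all but $C2^{-i}$ of its energy.
\end{enumerate}
The last property comes from \eqref{few} with $\eta=4^{-i}$.

By (3) and Step 3, every local limit along the columns is a solution $U(z)$ with $|U|\le1$ and $U'^2=2W(U)$. It is therefore $\pm1$ or a translate of $\pm w$. Let $\theta$ be the largest number of sequences of heights in $[-\frac34,\frac34]$, at mutual distances $\gg\ve$, that have nonconstant local limits along a common subsequence. Pass to that subsequence. By (1), $\theta\sigma\le\theta_0$.

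Along a further subsequence, each cube in (4) either stays within $O(\ve)$ of one of these $\theta$ heights or has energy tending to zero. Hence $\theta_0\le\theta\sigma+C2^{-i}$ for all $i$, and so $\theta_0=\theta\sigma$.

Finally, the average of $u$ over $q'\times\{z\}$ is continuous in $z$, and it converges locally uniformly in every local limit. On $[-\frac34,\frac34]$ it can therefore vanish only within $O(\ve)$ of the $\theta$ heights, and it changes sign across each of them. By (2), $\chi_+=(-1)^\theta\chi_-$.
\end{proof}

\section{Estimates near the light cone}\label{s4}

In this section and the next two, $u$ is as in Theorem \ref{t1}. Constants depend only on $W,\CC,A,\gamma_0$. In particular they do not depend on $\ve$. We write $r=|x|$, $\alpha=t-r$ and $\beta=t+r$. By \eqref{H} and the energy inequality, $u^\lambda$ satisfies
\begin{equation}\label{energy}
\int_{B_R}\rho_0(t)\le C(R+t+1/\lambda)^{n-1}.
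\end{equation}

\subsection{A relative energy}
Extend the unit normal of $\CC$ pointing into $\{\chi_0=1\}$ to a vector field $\xi$ that is smooth off the origin, homogeneous of degree zero, and satisfies
\begin{equation}\label{xi}
\xi\cdot x=0,\qquad(r\dv\xi)^2\le C(1-|\xi|^2).
\end{equation}
To do so, let $z$ be the signed distance to $\CC$ on the unit sphere. Multiply its gradient by an even cutoff $\zeta(z)$ with $\zeta(0)=1$ and $0\le\zeta\le(1-cz^2)_+$. Then \eqref{xi} holds because $\dv\xi=0$ on $\CC$, by minimality.

With $\Psi$ as in Section \ref{s3}, define
\[
\rho_*:=\rho_0-\xi\cdot\nabla\Psi(u)=\tfrac\ve2u_t^2+\tfrac1{2\ve}|\ve\nabla u-\Psi'(u)\xi|^2+P_*,
\]
where $P_*\ge(1-|\xi|^2)P$. In particular $\rho_*\ge\frac\ve2(u_t^2+u_r^2)+P_*$. The equation gives
\begin{equation}\label{rel}
\pp_t\rho_*=\dv\big[u_t(\ve\nabla u-\Psi'(u)\xi)\big]+u_t\Psi'(u)\dv\xi .
\end{equation}
The flux is bounded by $\rho_*-P_*$. By \eqref{xi}, the last term is bounded by $C\sqrt{P_*\rho_*}/r$.

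\begin{lemma}\label{shell}
For $\lambda\ge1$, the solution $u^\lambda$ satisfies
\begin{align}
\int_{t+\frac12<r<R}\rho_*(t)\,dx&\le CR^C\lambda^{-\gamma_0}&&(R\ge1,\ t\ge0),\label{ext}\\
\int_{|\alpha|\le2}\rho_*(t)\,dx&\le C(1+t^C\lambda^{-\gamma_0})&&(t\ge6).\label{sh}
\end{align}
\end{lemma}

\begin{proof}
For a radial cutoff $\vp$ we have
\begin{equation}\label{cal}
\int\vp\,\xi\cdot\nabla\Psi(u)=-\int\vp\,\Psi(u)\dv\xi .
\end{equation}
With $\chi_0$ in place of $u$, the right side equals $\sigma\int_\CC\vp$. Take $\vp$ nonincreasing, equal to $1$ on $B_R$ and supported in $B_{2R}$. Then \eqref{H} gives $\int_{B_R}\rho_*(0)\le CR^{n-1}\lambda^{-\gamma_0}$. Integrating \eqref{rel} over $\{t+\frac12<r<2R-t\}$ and applying Gr\"onwall's inequality, with rate $C/(t+\frac12)$, proves \eqref{ext}.

For \eqref{sh}, take a Lipschitz weight $\zeta(\alpha)\ge0$ equal to $(e^{-\alpha}-e^{-3})_+$ for $\alpha\ge-1$ and to $0$ for $\alpha\le-2$. Since $\zeta'\le-\zeta$ for $\alpha>-1$, \eqref{rel} and \eqref{ext} give
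\begin{align*}
\frac d{dt}\int\zeta\rho_*&\le\int\zeta\Big(-P_*+\frac Cr\sqrt{P_*\rho_*}\Big)+Ct^C\lambda^{-\gamma_0}\\
&\le\frac C{t^2}\int\zeta\rho_*+Ct^C\lambda^{-\gamma_0}.
\end{align*}
At $t=6$ the integral is bounded by \eqref{energy}, and \eqref{sh} follows.
\end{proof}

\subsection{Decay at hyperbolic infinity}
Let $\nabla^\perp u$ be the angular part of the spatial gradient. For an observer of the form $v=\kappa\pp_\beta+\kappa^{-1}\pp_\alpha$, put
\[
Y=\tfrac\ve2|\nabla^\perp u|^2-P,\qquad N=\ve\big(\kappa^2u_\beta^2+\kappa^{-2}u_\alpha^2\big).
\]
Then $Q=Y+O(N)$ and $D=Y+O(N)$. The observer $\pp_\tau$ corresponds to $\kappa^2=\beta/\alpha$.

To a function $H(\alpha,\beta)$ we associate the vector field
\begin{equation}\label{XH}
X_H=2r^{2-n}(H_\beta\pp_\alpha-H_\alpha\pp_\beta)=\tau^{-n}\sinh^{2-n}\!\eta\ (H_\eta\pp_s-H_s\pp_\eta),
\end{equation}
where the second expression holds inside the light cone. The metric is $-d\alpha\,d\beta+r^2g_{S^{n-1}}$, so for any radial field $X$,
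\[
T\cdot\nabla X=-2T_{\alpha\beta}(\pp_\alpha X^\alpha+\pp_\beta X^\beta)-2\ve u_\beta^2\,\pp_\alpha X^\beta-2\ve u_\alpha^2\,\pp_\beta X^\alpha+\frac{X^r}r\operatorname{tr}^\perp T .
\]
Here $T_{\alpha\beta}=\frac\ve4|\nabla^\perp u|^2+\frac12P$ and $\operatorname{tr}^\perp T=\ve|\nabla^\perp u|^2-(n-1)L$. For $X=X_H$ we have $\pp_\alpha X^\alpha+\pp_\beta X^\beta=-(n-2)X^r/r$, and hence
\begin{equation}\label{TX}
T\cdot\nabla X_H=\frac{X^r}r\big(Y+2(n-1)\ve u_\alpha u_\beta\big)-2\ve u_\beta^2\,\pp_\alpha X^\beta-2\ve u_\alpha^2\,\pp_\beta X^\alpha .
\end{equation}
Every term on the right vanishes for a radial wall at rest. This is why we use these fields.

\begin{lemma}\label{tail}
Let $v=\pp_\tau$. For all sufficiently small $\delta>0$ and large $s_0$, the following holds. If $2\le\eta_0\le\delta s_0+2$, and $\vp(s,\eta)$ is supported in $\mathcal R=\{|s-s_0|\le1,\ |\eta-\eta_0|\le1\}$ with $\|\vp\|_{C^1}\le1$, then
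\[
\int_{\mathcal R}N\tau^{-n}+\Big|\int\vp\,Y\tau^{-n}\Big|\le Ce^{-\eta_0}.
\]
\end{lemma}

\begin{proof}
These integrals are invariant under rescaling. We pass to $u^\lambda$ with $\lambda=e^{s_0-\eta_0+2}$. On $\mathcal R$ we then have $e^{-4}\le\alpha\le1$ and $e^{-4}\beta_1\le\beta\le\beta_1$, where $\beta_1=e^{2\eta_0}$. Since $\tau^{-n}\approx\beta_1^{-n/2}$ there, it suffices to prove
\begin{equation}\label{goal}
\int_{\mathcal R}N+\Big|\int\vp Y\Big|\le C\beta_1^{1/2}
\end{equation}
for all such $\vp$. For bounded $\beta_1$ this follows from \eqref{energy}, so we take $\beta_1$ large. Put $\Lambda=\lambda^{\delta_0}$ for a small fixed $\delta_0$. If $\delta$ is small, then $\beta_1\le\Lambda$. We use the observer with $\kappa^2=c_0\beta$, for a small constant $c_0$. This changes $N$ on $\mathcal R$ by a bounded factor.

Fix $\beta_0=20n$ and take $H=\zeta(\alpha)f(\beta)$, where
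\[
\zeta=(2-\alpha)_+^4\ \text{ for }\alpha\ge-1,\qquad f=\beta^{n-3/2}e^{-\beta/\Lambda}\ \text{ for }2\beta_0\le\beta\le\Lambda^2 .
\]
We cut off $\zeta$ and $f$ smoothly, so that $H=0$ if $\alpha\le-2$ or $\beta\notin(\beta_0,2\Lambda^2)$. Where both formulas hold, we have $\zeta\le|\zeta'|\le\zeta''$ and $|f'|\le f/2$. Therefore, in that region,
\[
\varpi:=\frac{X^r}r\approx|\zeta'|\beta^{-1/2}e^{-\beta/\Lambda},\qquad-\pp_\alpha X^\beta\ge c\beta\varpi,\qquad|\pp_\beta X^\alpha|\le C\beta^{-3/2}.
\]
If $c_0$ is small, \eqref{TX} gives
\begin{equation}\label{low}
T\cdot\nabla X_H\ge\varpi Q+c\beta\varpi\,\ve u_\beta^2-C\beta^{-3/2}\ve u_\alpha^2 .
\end{equation}
The last term has bounded integral over the support of $H$, by \eqref{sh}.

Three regions contribute only $O(1)$ to each term of \eqref{TX} and \eqref{low}. For $\beta\le3\beta_0$ this follows from \eqref{energy}. For $\beta\ge\Lambda^2/2$ it follows from the exponential factor. For $\alpha\le-\frac12$ it follows from \eqref{ext}, if $\delta_0$ is small, because
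\[
\ve(u_\alpha^2+u_\beta^2)\le\rho_*,\qquad|Y|\le C\sqrt{\rho_0\rho_*}.
\]
Let $\tilde\varpi\ge0$ be $\varpi$ cut off within these three regions, so that \eqref{low} holds on its support. Then \eqref{id1} yields
\[
\int\tilde\varpi Q+c\int\beta\tilde\varpi\,\ve u_\beta^2\le C .
\]
We apply Proposition \ref{virial} to the three nonnegative functions $\tilde\varpi$ and $\tilde\varpi\pm c\beta_1^{-1/2}\vp$. The error is at most $C\Lambda^C\lambda^{-\gamma}\le C$, again for $\delta_0$ small. We conclude that
\[
\int_{\mathcal R}\beta\,\ve u_\beta^2\le C\beta_1^{1/2},\qquad\Big|\int\vp Q\Big|\le C\beta_1^{1/2}.
\]
Since \eqref{sh} gives $\int_{\mathcal R}\beta^{-1}\ve u_\alpha^2\le C$, this proves \eqref{goal}.
\end{proof}

\section{The proof of Theorem \ref{t1}}

\subsection{The monotonicity formula}
Take $v=\pp_\tau$ and $H_0(\eta)=\int_0^\eta\sinh^{n-2}$. Then $X_{H_0}=\tau^{-n}(t,x)$, and
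\[
T\cdot\nabla X_{H_0}=\tau^{-n}D .
\]
Let $\psi\ge0$ be a smooth function of $\eta-\delta s$, equal to $1$ for $\eta\le\delta s-1$ and to $0$ for $\eta\ge\delta s$. Let $\Theta$ increase smoothly from $0$ to $1$ on $[-1,1]$, and write $\Theta_i=\Theta(s-s_i)$. For large $s_1$ we define
\begin{equation}\label{M}
\MM(s_1)=\int\Big(\Theta_1\,T\cdot\nabla X_{\psi H_0}-T\cdot\nabla X_{\Theta_1\psi H_0}\Big).
\end{equation}
These vector fields are smooth across $\eta=0$. The integrand is supported in the compact set $\{|s-s_1|\le1,\ \eta\le\delta s\}$.

\begin{prop}\label{mono}
If $\delta$ is small, then $|\MM|\le C$, and for large $s_1\le s_2$,
\begin{equation}\label{monot}
\MM(s_2)+\frac{n-1}2\int(\Theta_1-\Theta_2)\,\psi K\tau^{-n}\le\MM(s_1)+Ce^{-\gamma s_1}.
\end{equation}
Moreover, inserting in \eqref{M} a smooth cutoff to $\{\eta\le R\}$, for $R\ge3$, changes $\MM$ by at most $CRe^{-R}$.
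\end{prop}

\begin{proof}
For $\eta\ge1$, the functions $H=\psi H_0$ and $H=\Theta_1\psi H_0$ are $O(\eta\sinh^{n-2}\eta)$, and so are their derivatives in $(s,\eta)$. By \eqref{XH} and \eqref{TX},
\[
T\cdot\nabla X_H=\tau^{-n}\big(\vp_HY+O(\eta N)\big),
\]
where $\vp_H$ and its first derivatives are $O(\eta)$. Take a partition of unity in $\eta$ at unit scale. By Lemma \ref{tail}, the piece near $\eta_0$ contributes $O(\eta_0e^{-\eta_0})$ to $\MM$. Bounded values of $\eta$ are controlled by \eqref{energy}. This proves the first and the last assertion.

Identity \eqref{id1} for $X_{(\Theta_1-\Theta_2)\psi H_0}$ gives
\[
\MM(s_1)-\MM(s_2)=\int(\Theta_1-\Theta_2)\,T\cdot\nabla X_{\psi H_0}.
\]
The function $T\cdot\nabla X_{\psi H_0}$ differs from $\psi D\tau^{-n}$ only where $\delta s-1\le\eta\le\delta s$. By Lemma \ref{tail}, this difference contributes $O(s_1e^{-\delta s_1})$.

By \eqref{D}, it remains to bound $\int(\Theta_1-\Theta_2)\psi Q\tau^{-n}$ from below. Take a partition of unity in $s$ at unit scale, and rescale the piece near $s_0$ by $\lambda=e^{s_0}$. Proposition \ref{virial} applies with $\Lambda,E\le Ce^{C\delta s_0}$ and $\ve\le e^{-s_0}$. For small $\delta$, the piece is therefore at least $-Ce^{-\gamma s_0}$. Summing over the pieces proves \eqref{monot}.
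\end{proof}

\subsection{Passage to the limit}
Letting $s_2\to\infty$ in \eqref{monot}, we find that $\int\Theta_1\psi K\tau^{-n}<\infty$. So for $u^\lambda$, as $\lambda\to\infty$, we have $K\to0$ in $L^1_\loc(\{|x|<t\})$. Proposition \ref{compact}, with $M=\HH^n$ and $\Omega=e^s$, gives all the conclusions of the theorem in that region.

In $\{|x|>t\}$, \eqref{ext} and scaling give $\rho_*\to0$ in $L^1_\loc$, locally uniformly in $t\ge0$. Hence $\pp_t\Psi(u^\lambda)\to0$ and $u^\lambda\to\chi_0$. The formula for $\rho_*$ shows that $L-2P\to0$ and that
\[
T=-\big(\xi\cdot\nabla\Psi(u^\lambda)\big)(g-\xi\otimes\xi)+o(1)\quad\text{in }L^1_\loc .
\]
So $T$ converges there to the tensor of $\R\times\CC$ with multiplicity one.

No energy concentrates on the light cone. Indeed, for $t$ in a compact subset of $(0,\infty)$ and small $\varsigma$, estimate \eqref{sh} for $u^{\varsigma\lambda}$ and identity \eqref{cal} give
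\[
\limsup_{\lambda\to\infty}\int_{|t-r|\le\varsigma}\rho_0(t)\,dx\le C\varsigma^{n-1}+C\varsigma .
\]
Thus $T[u^{\lambda_j}]\rightharpoonup T_\Gamma$ in all of $\{t>0\}$, and $\dv T_\Gamma=0$ by \eqref{id1}. Since $|\pp\Psi(u)|\le C\rho_0$, the function $\chi$ does not jump across the light cone. The same bound shows that $\Psi(u^\lambda)$ is uniformly Lipschitz in $t$ with values in $L^1_\loc$. Together with \eqref{energy} and \eqref{W2}, this gives convergence in $L^2_\loc$ at each time. \qed

\section{The proof of Theorem \ref{t2}}

{\bf 1}. Let $V$ be any limit given by Theorem \ref{t1}. By the theorem of Allard and Almgren \cite{AA}, $V$ is a locally finite network of geodesic arcs in $\HH^2$ with integer multiplicities, balanced at each vertex. We discard vertices at which all edges are collinear. In the variable $x/t$, geodesics are straight segments.

We claim that for continuous $f$ on the circle and $f_1\in C_c(\R)$,
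\begin{equation}\label{ends}
\lim_{R\to\infty}\int f(\omega)f_1(\eta-R)\,d\|V\|=\sum_if(\omega_i)\int f_1 .
\end{equation}
We may assume that $f$ and $f_1$ are smooth and nonnegative, with $\int f_1=1$. Let $F_1(\eta)=\int_{-\infty}^\eta f_1$. The current $T_\Gamma(\pp_t,\cdot)$ is divergence free. We test it with $f(\omega)F_1(\eta-R)F_0(t,r)$, where $F_1$ is taken to be $1$ for $r\ge t$, and $F_0\ge0$ is compactly supported in $\{t>0\}$ with $\int F_0(t,t)\,dt=1$.

As $R\to\infty$, the terms in which $F_1$ is not differentiated converge to the contribution of the exterior rays, which is $\sigma\sum_if(\omega_i)$ after a common change of sign. Since $\pp_t=\cosh\eta\,\pp_\tau-\tau^{-1}\sinh\eta\,\pp_\eta$, the remaining term is then
\[
-\sigma(1+o(1))\int f(\omega)f_1(\eta-R)\,|\Pi\pp_\eta|^2\,dV .
\]
Finally, $\int(1-|\Pi\pp_\eta|^2)\,dV<\infty$ by the bound on $N$ in Lemma \ref{tail}. This proves \eqref{ends}.

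\medskip
{\bf 2}. For a stationary network in $\HH^2$, the ratio $\|V\|(B_R(y))/R$ is nondecreasing in $R$. As $R\to0$ it tends to the degree of $y$, counted with multiplicity. So $\|V\|(B_1(y))\ge3$ at every vertex. But \eqref{ends} gives $\|V\|(B_1(y))\le2+o(1)$ as $y\to\infty$. Hence there are finitely many vertices. By \eqref{ends} again, there is exactly one end at each $\omega_i$, it has multiplicity one, and there are no other ends.

A given weighted graph, with its ends labeled by the $\omega_i$, has at most one such realization. To see this, consider the weighted length as a function of the positions of the vertices, measuring each unbounded edge by a Busemann function. This function is convex, and balanced networks are its critical points. It is therefore constant along the geodesic joining two of them. In negative curvature, the second variation of an edge vanishes only if its endpoints move along that edge. Each vertex has two noncollinear edges, so no vertex moves.

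Thus there are only countably many possible limits $V$, and each determines $\Gamma$ and $\chi$. The limit set as $\lambda\to\infty$ of the continuous precompact curve $(T[u^\lambda],u^\lambda)$ is a connected metrizable space. Being countable, it is a single point. This proves (1).

\medskip
{\bf 3}. Let $l=4$. By \eqref{ends}, $\|V\|(B_R(y))=4R+o(R)$, so all degrees are at most $4$. They are even, because $\chi$ changes sign exactly across edges of odd multiplicity. Four unit vectors in the plane with zero sum form two opposite pairs. Hence every edge continues straight through each vertex, and $V$ is a union of complete geodesics with four ends in total. This proves (2).

\medskip
{\bf 4}. We compute the limit of $\MM$. When $n=2$ we have $H_0=\eta$ and $X_{\Theta H_0}=\tau^{-2}(\Theta\pp_s-\Theta'\eta\pp_\eta)$. By Theorem \ref{t1} and the last assertion of Proposition \ref{mono},
\[
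\lim_{s\to\infty}\MM(s)=\sigma\int\big(1-\dv_\Pi(\eta\pp_\eta)\big)\,dV .
\]
For the geodesic from $\omega_i$ to $\omega_j$, the integral equals
\[
\lim_{R\to\infty}\big(\text{length in }B_R-2R\big)=2\log\tfrac12|\omega_i-\omega_j| .
\]
Number the $\omega_i$ cyclically. Ptolemy's theorem states that
\[
|\omega_1-\omega_3||\omega_2-\omega_4|=|\omega_1-\omega_2||\omega_3-\omega_4|+|\omega_1-\omega_4||\omega_2-\omega_3| .
\]
So the value $\MM_\times$ for the crossing chords is strictly larger than the other two values. By \eqref{monot}, the walls reconnect if and only if
\begin{equation}\label{crit}
\MM(s_1)+Ce^{-\gamma s_1}<\MM_\times\quad\text{for some large }s_1 .
\end{equation}
The constants here depend on the data only through $A$ and $\gamma_0$. For the $\phi^4$ model, $\MM(s_1)$ depends continuously on the data in $H^1_\loc\times L^2_\loc$. Hence \eqref{crit} is an open condition.

\medskip
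{\bf 5}. It remains to find data that satisfy \eqref{crit}. By scaling, we are free to take $\ve$ small. Choose two nonadjacent sectors of $\R^2\setminus\CC$ with angles less than $\pi$. Round off their corners inside $B_1$ to get two disjoint smooth convex sets, and let $c_1,c_2$ parametrize their boundaries by arclength. The surfaces
\[
(t,y)\mapsto\Big(t,\ \tfrac12\big(c_i(y+t)+c_i(y-t)\big)\Big)
\]
are smooth, embedded, timelike and minimal, and they start at rest. They are disjoint by convexity. Their union $\Sigma$ blows down to a configuration with disjoint chords.

Fix $s_1$, and choose $R$ so that the integrand of \eqref{M} is supported in $\{t+|x|<R\}$. Join the two curves very far from the origin into one closed curve whose evolution is smooth and embedded for $t\le2R$. By \cite[Theorem 1]{dPJM} and the expansion given there, there are solutions that follow this evolution. Their stress tensors converge to $T_\Sigma$ in $\{t+|x|<R\}$ as $\ve\to0$. Their data differ by $O(\ve)$ in $C^1\times C^0$ from the standard data $(w(z/\ve),0)$, where $z$ is the signed distance to the curve, smoothed away from it.

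In $B_{3R}\setminus B_{2R}$, glue these data to the standard data for the two unbounded curves. For $\ve\le\ve(R)$, the result satisfies \eqref{H} with $A$ independent of $R$ and $\ve$. By finite speed of propagation, $\MM(s_1)$ converges as $\ve\to0$ to the number $\MM_\Sigma(s_1)$ obtained by inserting $T_\Sigma$ in \eqref{M}.

The uniform cutoff estimate in Proposition \ref{mono} passes to $\MM_\Sigma$. So, as $s_1\to\infty$, $\MM_\Sigma(s_1)$ tends to the value for the disjoint chords, which is less than $\MM_\times$. Taking $s_1$ large and then $\ve$ small gives \eqref{crit}. \qed

\section{The proof of Theorem \ref{t3}}

Let $s=\int dt/a$ be conformal time, and let $\dot a=d\log a/ds=pt^{p-1}\le1$. The energy identity gives
\begin{equation}\label{dE}
\frac{dE}{ds}=-\dot a\int_M(nK+G),\qquad\frac{d(aE)}{ds}=-\dot a\,a\int_MD .
\end{equation}
On a window $|s-s_0|<2$, put $\ve=1/a(s_0)$. Then $u$ solves $\ve^2\Box u=W'(u)$ for the metric $\ve^2g=\Omega^2(-ds^2+g_M)$, where $\Omega=a/a(s_0)$. The densities for this metric are $a(s_0)$ times the original ones. The functions $\Omega$ and $\dot a/\dot a(s_0)$ are uniformly smooth and uniformly positive, and $E$ changes by at most a bounded factor in each window.

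\medskip
{\bf 1}. We first show that $E\to0$. By \eqref{dE}, $E$ is nonincreasing and $\int_M(K+G)$ is integrable with respect to $d\log a$. So there is a sequence of windows on which $K+G\to0$ in $L^1(ds\,d\mathrm{vol}_M)$. On these windows, the mixed tensor $T$ differs from $-W(u)$ times the identity by $o(1)$ in $L^1$.

By \eqref{id1} and Lemma \ref{const}, $W(u)$ converges in $L^1_\loc$ to a constant, which must be $\lim E/\mathrm{vol}(M)$. Identity \eqref{id2}, with $k$ from \eqref{k}, gives $kW'(u)\to0$ in $L^1_\loc$. Since $kW'$ is bounded below away from $0$ and $\pm1$, the constant is $0$ or $W(0)$. The hypothesis excludes $W(0)$.

\medskip
{\bf 2}. Fix a smooth kernel of integral one that is positive exactly on $(-1,1)$. Let $\mathcal E$ and $\mathcal K$ be its convolutions in $s$ with $aE$ and with $a\int_MK$. We apply Proposition \ref{virial} in finitely many charts. With \eqref{dE} and \eqref{D}, it gives
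\[
\frac{d\mathcal E}{d\log a}\le-c\,\mathcal K+C\big(a^{-1}+E\big)^\gamma\,\mathcal E .
\]
By Step 1, the coefficient of $\mathcal E$ is eventually less than $\frac12$. Hence $\mathcal E\le Ca^{1/2}$, that is, $E\le Ca^{-1/2}$. The coefficient is therefore integrable with respect to $d\log a$. It follows that $\mathcal E$ has a finite limit and that
\[
\int^\infty\mathcal K\,d\log a<\infty .
\]
So $\mathcal K\to0$ outside a set $\mathcal B$ of finite logarithmic measure. If $p=1$, then $d\log a=ds$ and $\mathcal K$ is Lipschitz in $s$, so we may take $\mathcal B$ empty.

\medskip
{\bf 3}. Let $t_j\to\infty$ outside $\mathcal B$. Proposition \ref{compact} applies on the windows of radius one centered at these times, with $\mu_j=a\rho\,ds\,d\mathrm{vol}_M$. By the local energy identity, $\int_Mf\,a\rho$ is uniformly Lipschitz in $s$ for each $f\in C^1(M)$. Likewise $\Psi(u)$ is uniformly Lipschitz in $s$ with values in $L^1(M)$. So the convergence holds at the times $t_j$ themselves.

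Finally, $aE$ has the same limit as $\mathcal E$. For $p=1$ this follows from the convergence just proved. For $p<1$ it follows from \eqref{dE}, since $\dot a\to0$. \qed

\appendix
\section{Functions with a two-sided Hessian bound}\label{app}

\begin{proof}[Proof of Lemma \ref{hess}]
Normalize the measure of the torus to be one. Choose an open set $Z'\supset Z$ of measure at most $\frac12(\delta/2)^d$. Choose a smooth function $F\ge1$ with $F=1$ off $Z'$ and $F\ge2(2/\delta^2)^d$ on $Z$. Put $\vartheta=\delta/(1+\delta)$. We first find a smooth periodic function $\psi$ and a constant $c_*>0$ such that
\begin{equation}\label{MA}
I+D^2\psi>0,\qquad\det(I+D^2\psi(z))=c_*F\big(z+\vartheta\nabla\psi(z)\big).
\end{equation}

We use the theory of periodic optimal transport \cite{CE}, together with Caffarelli's regularity theory \cite{Ca}. Let $f$ be a probability density on the torus, bounded above and away from zero. There is a unique periodic $\psi$ of mean zero such that $\frac12|z|^2+\psi$ is convex and $z+\nabla\psi$ pushes $f\,dz$ forward to $dz$. This function lies in $C^{1,\alpha}$ for some $\alpha>0$. If $f$ is H\"older continuous, then $\psi$ has H\"older continuous second derivatives and $\det(I+D^2\psi)=f$.

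The periodic functions of mean zero with $D^2\psi\ge-I$ form a compact convex subset of $C^0$. Send such a $\psi$ to the transport potential of the density proportional to $F(z+\vartheta\nabla\psi)$. Uniform convergence in this set implies convergence of the gradients almost everywhere, so the map is continuous by uniqueness. Schauder's theorem gives a fixed point. By the regularity statements it solves \eqref{MA}, and it is smooth.

The map $x=z+\vartheta\nabla\psi(z)$ is a diffeomorphism of the torus. Define
\[
h(x)=\vartheta\psi(z)+\tfrac12\vartheta^2|\nabla\psi(z)|^2 .
\]
Then $\nabla h(x)=\vartheta\nabla\psi(z)$, so that
\[
x-\nabla h(x)=z,\qquad x+\delta^{-1}\nabla h(x)=z+\nabla\psi(z).
\]
Differentiating these relations gives $-\delta I<D^2h<I$ and
\[
\det(I+\delta^{-1}D^2h)=c_*F(x)\det(I-D^2h).
\]
Both determinants have integral one, and the first is at most $(2/\delta)^d$. Integrating over the complement of $Z'$ shows that $c_*\ge\frac12$. Consequently $\det(I-D^2h)\le\delta^d$ on $Z$. There the largest eigenvalue of $D^2h$ is at least $1-\delta$, and so $\Delta h\ge1-d\delta$.

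Finally, on each line in the direction $e_i$, the function $\pp_ih$ is periodic, has mean zero, and has derivative at least $-\delta$. Hence $|\pp_ih|\le4\delta$.
\end{proof}

\end{document}
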